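\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ab}{\mathbf{A}}
\newcommand{\Mb}{\mathbf{M}}
\newcommand{\Eb}{\mathbf{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Uc}{\mathcal{U}}
\newcommand{\Fam}{\mathcal{M}}
\newcommand{\Hard}{\mathsf{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,\,#2\rangle}
\DeclareMathOperator{\tr}{tr}

\newtheorem{lem}{Lemma}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{assump}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Finite-Time Limits of Distributed Policy Evaluation:\\
TD(0) Is Nearly Optimal Below Quadratic Memory}
\author{Claude}
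\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider policy evaluation with $K$ linear features and horizon $H=1/(1-\gamma)$, carried out by one agent or by a network of agents. Temporal-difference learning, TD(0), stores $O(K)$ numbers, and its finite-time bounds deteriorate with $H$. Least-squares TD (LSTD) stores $K^2$ numbers and can use far fewer samples. We prove that this gap is forced by memory. There is a family of on-policy problems, with independent samples and orthonormal features, on which LSTD needs $O(K)$ samples and TD(0) needs $O(KH)$. On this family, every algorithm with at most $K^2/H^{O(1/\delta)}$ bits of total memory needs $\widetilde\Omega(KH^{1-\delta})$ samples to reach even constant relative accuracy. Computation and communication are unrestricted. In particular, for every fixed $c\in(0,1)$, algorithms with $K^{2-c}$ bits need polynomially more samples than LSTD. The same construction shows that streaming least squares with condition number $\kappa$ needs $K\kappa^{1/2-\delta}$ samples under a similar memory bound.
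\end{abstract}

\section{Introduction}

Most methods in reinforcement learning (RL) rest on policy evaluation, that is, on estimating the value function of a fixed policy from observed transitions. When the state space is large, the value function is sought in the span of $K$ features. The task is then to solve a $K\times K$ linear system that can be seen only through samples.

There are two classical ways to do this. Temporal-difference learning, TD(0), keeps one vector of length $K$ and corrects it after each transition \cite{Sutton,TVR}. Least-squares TD (LSTD) accumulates the whole empirical system and solves it \cite{BB}. LSTD is often much more economical with data, but it stores a $K\times K$ matrix. Many algorithms have been designed to approach the sample efficiency of LSTD at a cost closer to that of TD(0); see, for example, \cite{GPW,PWW}.

The choice matters in multi-agent reinforcement learning (MARL), where agents are often small devices. Doan, Maguluri and Romberg \cite{DMR} gave the first finite-time analysis of distributed TD(0), and set least-squares methods aside because of their cost per iteration. Their bounds grow with the horizon $1/(1-\gamma)$ and with the condition number of the linear system. This paper asks whether a better algorithm of comparable size could remove that dependence on problems where LSTD does not suffer from it. We show that none can.

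\subsection{Existing Literature}

Upper bounds for TD(0) are now well developed. They cover Markovian data and unprojected iterates \cite{BRS,SY}, high-probability guarantees \cite{STNM,LWC}, and linear speedup in networks \cite{TPO}. Recent bounds avoid the smallest eigenvalue of the feature covariance \cite{LO,KB}, but they still depend on the horizon.

The known lower bounds are mainly of two kinds. Statistical lower bounds, such as those in \cite{LWC,LLP}, apply to all estimators, so they cannot separate TD(0) from LSTD. Oracle lower bounds of order $1/(1-\gamma)$ \cite{GG,LLP} assume that the iterates stay in the span of past Bellman residuals. They count operator evaluations and do not cover general algorithms with small memory. Separations between particular model-free and model-based algorithms are given in \cite{TR}.

Lower bounds that assume nothing except limited memory are known for sparse regression \cite{SD}, parity learning \cite{Raz}, and nonsmooth convex optimization and feasibility \cite{MSSV,Blanchard}. Two works on linear systems are closest to ours. Dagan, Kur and Shamir \cite{DKS} show that quadratic space is necessary when the equations arrive in a worst-case stream. Sharan, Sidford and Valiant \cite{SSV} treat independent isotropic Gaussian equations, and show that $\Omega(K\log\log(1/\epsilon))$ samples are needed for accuracy $\epsilon$ below quadratic memory. With isotropic covariates no gap is possible at constant accuracy, since stochastic gradient descent then succeeds with $O(K)$ samples. They conjectured that ill-conditioning forces either quadratic memory or $K\,\mathrm{poly}(\kappa)$ samples. To our knowledge, no lower bound that grows polynomially with the horizon or the condition number has been proved for memory-bounded algorithms with independent samples, on problems that least squares solves with $O(K)$ samples.

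\subsection{Main Contributions}

Write $H=1/(1-\gamma)$. We construct a family of policy evaluation problems with the following sample complexities at constant relative accuracy.
\begin{center}
\begin{tabular}{lll}
\hline
Algorithm & Memory & Samples\\
\hline
LSTD & $O(K^2)$ numbers & $O(K)$\\
TD(0) & $O(K\log K)$ bits & $O(KH)$\\
Any algorithm & at most $K^2/H^{O(1/\delta)}$ bits & $\widetilde\Omega(KH^{1-\delta})$\\
Any algorithm & at most $K^2/H^{O(\log H)}$ bits & $\Omega(KH/\log^2H)$\\
\hline
\end{tabular}
\end{center}
The last two rows are the main result (Theorem~\ref{thm:lower}). They hold for every network topology and every communication protocol. They cover momentum, variance reduction, replay buffers, sketches and low-rank preconditioners, as long as these fit in the stated memory. The horizon may be a power of $K$, so the separation from LSTD is polynomial in the dimension. Corollary~\ref{cor:ls} gives the analogous statement for least squares, which is a version of the conjecture in \cite{SSV}.

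The hard instance hides a long product of rotations and is a linear analogue of pointer chasing \cite{NW}. The usual arguments for pointer chasing do not apply directly, because any stretch of the sample stream reveals part of every rotation. We integrate by parts in the middle rotation instead. Each resulting term belongs to one window of time, and can be charged either to the first half of the product or to the second. This doubles the time lower bound and costs a polynomial factor in the error. A second form of the argument charges both halves at once and squares the error, which repays that factor.

\section{Centralized Temporal-Difference Learning}

A fixed policy induces a Markov chain with stationary distribution $\pi$ and a reward function $r$. For a discount factor $\gamma\in(0,1)$, the value function is
\[
J^*(s)=\E\Big[\sum_{k\ge0}\gamma^k r(s(k))\Bigm| s(0)=s\Big].
\]
It is approximated by $\tilde J(s,\theta)=\phi(s)^T\theta$, where $\phi(s)\in\R^K$. As in \cite{DMR}, the data are independent tuples $(s,s',r(s))$, where $s\sim\pi$ and $s'$ is a successor of $s$. Write $\phi=\phi(s)$, $\phi'=\phi(s')$ and $\psi=\phi-\gamma\phi'$. The target $\theta^*$ solves the projected Bellman equation
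\begin{equation}\label{eq:bellman}
\Ab\theta^*=b,\qquad \Ab=\E[\phi\psi^T],\qquad b=\E[r\phi].
\end{equation}
TD(0) processes a sample by the update $\theta\leftarrow\theta+\alpha(r-\psi^T\theta)\phi$. LSTD replaces the expectations in \eqref{eq:bellman} by sample averages and solves the resulting system.

Our features will satisfy $\E[\phi\phi^T]=I$. The parameter error $\|\theta-\theta^*\|$ therefore equals the error of the value function in the $\pi$-weighted norm. Throughout, $\|\cdot\|$ is the Euclidean norm or the operator norm, $\|\cdot\|_F$ is the Frobenius norm, and $\ip{\cdot}{\cdot}$ is the Euclidean or the trace inner product.

\section{Multi-Agent Reinforcement Learning}

In the model of \cite{DMR}, $N$ agents observe the same transitions. Agent $v$ has a private reward $r_v$, and the agents evaluate the mean reward $r=\frac1N\sum_v r_v$. They communicate over a given sequence of graphs.

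\subsection{Distributed TD(0) and Algorithms with Bounded Memory}

Distributed TD(0), without projection, is the recursion
\begin{equation}\label{eq:dtd}
\theta_v(k+1)=\sum_{u}w_{vu}(k)\theta_u(k)+\alpha\big(r_v(k)-\psi(k)^T\theta_v(k)\big)\phi(k),
\end{equation}
where the weights $w_{vu}(k)$ are doubly stochastic and supported on the current graph. Its average $\bar\theta(k)=\frac1N\sum_v\theta_v(k)$ follows centralized TD(0) exactly. We compare it with all algorithms of the following kind.

\begin{assump}\label{as:memory}
Between consecutive samples, the joint state of all agents takes at most $2^m$ values. The next state is an arbitrary measurable, possibly randomized and time-dependent, function of the current state and the new sample. The estimate $\hat\theta(k)$ after $k$ samples is an arbitrary function of the state.
\end{assump}

We call this an \emph{$m$-bit algorithm}. Any amount of computation and communication may take place between two samples. The estimate may be that of one agent or any combination of the agents' estimates. In the lower bound all agents have the same reward function, and the algorithm knows it and the feature map at no cost in memory. Only the transition law is unknown.

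\subsection{Sample Complexity under a Memory Constraint}

Let $H,d\ge2$ be integers, and put
\[
K=Hd,\qquad \gamma=1-\frac1H,\qquad \sigma=\frac1{H^2},\qquad \rho=\sqrt{1-\sigma^2},\qquad \beta=\gamma\rho .
\]
Vectors in $\R^K$ are divided into $H$ blocks of length $d$, indexed by the integers modulo $H$.

\begin{assump}\label{as:family}
The problem belongs to the following family $\Fam(H,d)$, whose members are specified by rotations $M_0,\dots,M_{H-1}\in SO(d)$ and a unit vector $x\in\R^d$. A state is a pair $(j,g)$, where $j$ is a block index and $g\in\R^d$. Its successor is
\[
(j-1,\ \rho M_j^Tg+\sigma z),\qquad z\sim\mathcal N(0,I_d).
\]
The feature $\phi(j,g)$ equals $\sqrt H\,g$ in block $j$ and zero elsewhere. The reward is $r=b^T\phi$, where $b$ equals $x$ in block $0$ and zero elsewhere.
\end{assump}

Under the stationary distribution, $j$ is uniform and $g$ is an independent standard Gaussian vector. Hence $\E[\phi\phi^T]=I$, and $b$ is the vector in \eqref{eq:bellman}. Define the orthogonal matrix $\Mb$ by $(\Mb\theta)_j=M_j\theta_{j-1}$. Then
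\begin{equation}\label{eq:star}
\Ab=I-\beta\Mb,\qquad \theta^*=b+\beta\Mb\theta^*,
\end{equation}
and $J^*=\phi^T\theta^*$ exactly. The condition number of $\Ab$ is at most $2H$. Remark~\ref{rem:finite} passes to finite chains with bounded features and rewards.

Our first result is the lower bound.

\begin{thm}\label{thm:lower}
Let $H\ge10^6$, let $i$ be an integer with $1\le i\le\log_2H$, and suppose that
\begin{equation}\label{eq:hyp}
K\le m\le \frac{K^2}{H^{50i}},\qquad k\le\frac{K\,H^{1-1/(i+1)}}{10^4\,i\log_2H}.
\end{equation}
For every $m$-bit algorithm there is a problem in $\Fam(H,d)$ on which
\[
\Pp\Big(\|\hat\theta(k)-\theta^*\|^2\ge\tfrac12\|\theta^*\|^2\Big)\ge1-\frac1H .
\]
\end{thm}

Two choices of parameters illustrate the theorem. First, fix $\gamma$, take $i=\lfloor\log_2H\rfloor$, and let $K$ grow. Every algorithm with $o(K^2)$ bits then needs $\Omega(KH/\log^2H)$ samples. Second, let $m=K^{2-c}$ with $c\in(0,1)$, and take $i=1$ and $H\approx K^{c/50}$. Every such algorithm then needs $\Omega(K^{1+c/100}/\log K)$ samples. We have not optimized the constants.

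Our second result shows that the lower bound is nearly attained by TD(0), and that it fails without the memory constraint.

\begin{thm}\label{thm:upper}
Let $H\ge6$. The following hold for every problem in $\Fam(H,d)$.
\begin{enumerate}[1.]
\item Distributed TD(0) with $\bar\theta(0)=0$ and $\alpha=1/(6K)$ satisfies
\[
\E\|\bar\theta(k)-\theta^*\|^2\le\Big(e^{-k/(6KH)}+\frac1{3H^3}\Big)\|\theta^*\|^2 .
\]
\item With $k\ge32K$ samples, the LSTD estimate satisfies $\|\hat\theta(k)-\theta^*\|\le\frac2H\|\theta^*\|$ with probability at least $1-3He^{-d/2}$.
\end{enumerate}
\end{thm}

Thus $30KH$ samples bring the relative mean squared error of TD(0) below $0.01$. We show after the proof that one agent can achieve this with $O(K\log K)$ bits.

The discount factor is not the only source of the difficulty. The pairs $(\psi,r)$ define an ordinary regression problem, in which ill-conditioning plays the role of the horizon. Let $\theta^\circ$ minimize $\E(r-\psi^T\theta)^2$.

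\begin{cor}\label{cor:ls}
Under the hypotheses of Theorem~\ref{thm:lower}, the matrix $\E[\psi\psi^T]$ has condition number at most $\kappa=4H^2$. For every $m$-bit algorithm that reads $k$ independent pairs $(\psi,r)$, there is a problem in $\Fam(H,d)$ on which $\|\hat\theta-\theta^\circ\|\ge\frac23\|\theta^\circ\|$ with probability at least $1-1/H$. On every problem in the family, ordinary least squares with $32K$ or more pairs achieves $\|\hat\theta-\theta^\circ\|\le4H^{-1/2}\|\theta^\circ\|$ with probability at least $1-2/H$.
\end{cor}

The exponent of $\kappa$ in this lower bound approaches $1/2$, which is the exponent of accelerated stochastic gradient methods \cite{JKKNS}. The conjecture in \cite{SSV} is stated for Gaussian covariates and exact labels. Our covariates are a mixture of Gaussians and our labels carry a small amount of noise, so the corollary does not settle its literal form.

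\begin{remark}[Finite chains]\label{rem:finite}
Round each coordinate of $g$ toward zero onto a finite grid, in both $s$ and $s'$. The two rounded states have the same marginal, so they form a stationary transition of a finite Markov chain. This chain is irreducible because the Gaussian transition density is positive. Its features and rewards are bounded. As the grid grows and becomes finer, its feature covariance, $\Ab$, $b$ and $\theta^*$ converge to those above, uniformly over the family.

An algorithm for the finite chain yields one for the Gaussian chain with the same memory, since it can round each sample first. The proof of Theorem~\ref{thm:lower} gives the constant $0.57$ in place of $1/2$, so the theorem holds as stated on a sufficiently fine grid. For fixed $k$, Theorem~\ref{thm:upper} holds there with arbitrarily small loss, by continuity. Rescaling the features to have norm at most one, with the corresponding change of stepsize, leaves all relative errors unchanged. The separation therefore holds under the assumptions of \cite{DMR} on the chain, the rewards and the features.
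\end{remark}

\begin{remark}[Independent samples at the agents]
The proof uses the memory bound only at the ends of segments of at most $K/8$ samples. If $N\le K/16$ agents each draw an independent sample at every step, we can choose segments that consist of whole steps and contain at least $K/16$ samples. The lower bound then holds for the total number of samples, with a loss of at most a factor of two.
\end{remark}

\section{Finite-Time Analysis}

This section proves Theorems~\ref{thm:lower} and~\ref{thm:upper} and Corollary~\ref{cor:ls}. We begin with a prediction game that is suited to induction, and with four lemmas about it. The lemmas are proved in Appendix~\ref{app}.

\subsection{Notation and Preliminary Results}

Until the end of Section~\ref{sec:lower}, fix $H,i,d,m$ as in Theorem~\ref{thm:lower}, and put
\[
n=\lfloor d/2\rfloor,\qquad \eps=\frac m{d^2},\qquad \Lambda=H^7,\qquad \nu=\Lambda^{-3i-3},\qquad L=\lceil\log_2(6/\nu)\rceil .
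\]
From \eqref{eq:hyp} and $H\ge10^6$ we have
\begin{equation}\label{eq:params}
m\ge d\ge H^{49i},\qquad \frac1d\le\eps\le H^{2-50i}\le\frac{\nu}{4800H},\qquad L+1\le43\,i\log_2H\le\frac H{10}.
\end{equation}

\paragraph{The game.}
A \emph{chain} of length $\ell$ consists of independent Haar matrices $M_1,\dots,M_\ell\in SO(d)$. Its product is $W=M_\ell\cdots M_1$. The \emph{input} $x$ is uniform on the unit sphere and independent of everything else. A \emph{batch} for $M_j$ is a pair
\[
(G,\ \rho M_jG+\sigma Z),
\]
where $G$ and $Z$ are fresh independent $d\times n$ standard Gaussian matrices. The data $X_t$ of \emph{window} $t$ consist of one batch for each matrix of the chain.

A \emph{learner} has two fixed times $1\le t_0\le t_1\le H$ and at most $e^m$ states. One state, $\partial$, is absorbing and means that the learner has halted. The initial state $S_0$ is fixed. The learner uses fresh private coins in each window and acts as follows.
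\begin{enumerate}[(a)]
\item In window $t_0$ it first sees $(S_{t_0-1},X_{t_0})$ and may halt. It is then shown $x$.
\item In each window $t<t_1$ it computes $S_t$ from $(S_{t-1},X_t)$, and also from $x$ if $t\ge t_0$.
\item In window $t_1$ it computes from $(S_{t_1-1},X_{t_1},x)$ a $d\times d$ matrix $Q$ with $\|Q\|\le1$ and $\|Q\|_F^2\le\omega d$. A learner that has halted outputs $Q=0$.
\end{enumerate}
The constant $\omega$ is the \emph{width} of the learner, and $t_1-t_0$ is its \emph{delay}. Let $\chi$ be the indicator that the learner has not halted when $x$ is shown, and let $p=\E\chi$ be its \emph{survival probability}. Its \emph{score} is
\[
\Psi=\E\|QWx\|^2\le p .
\]
One may think of $Q$ as the projection onto a subspace in which the learner believes $Wx$ to lie. We say that $\Hard(\ell,\Delta;a,\eta,\xi)$ holds if every learner for a chain of length $\ell$ with delay less than $\Delta$ satisfies
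\begin{equation}\label{eq:P}
\Psi\le p\,(a\omega+\eta)+\xi .
\end{equation}
The first lemma starts the induction.

\begin{lem}\label{lem:base}
If $L\le\ell\le H$, then $\Hard(\ell,1;6,\nu,2e^{-d})$ holds.
\end{lem}

\paragraph{Splitting a chain.}
The remaining lemmas concern a learner for a chain of length $2\ell+1$. Write $W=W_2MW_1$, where $M$ is the middle matrix and $W_1,W_2$ are the products of the first and second halves. Put
\[
y=MW_1x,\qquad \Gamma=W_2^TQ^TQW_2,\qquad\text{so that}\qquad \Psi=\E\ip{y}{\Gamma y}.
\]
Let $G_t,Z_t$ be the Gaussian matrices in the batch for $M$ in window $t$. Let $X_t'$ be the remaining batches of that window. Define
\[
\Gc_t=(M,x,S_{t-1},X_t'),\qquad \Omega_t=Z_t(MG_t)^T,\qquad
U_t=\frac{\Omega_t}{16d}\,\ind\big\{\|G_t\|,\|Z_t\|\le4\sqrt d\big\},
\]
and $\Uc_t=\{U_t,U_t^T\}$. Note that $\|U_t\|\le1$.

The second lemma divides the score among the windows. It comes from integration by parts on $SO(d)$, a standard tool in Stein's method for matrix groups \cite{Meckes08}.

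\begin{lem}\label{lem:ibp}
Suppose that $D\ge0$ satisfies
\begin{equation}\label{eq:D}
|\E\ip{Uy}{\Gamma y}|\le\sqrt{\Psi D}+e^{-d}
\end{equation}
for all $t\le t_1$ and $U\in\Uc_t$. Then $\Psi\le2p\omega+\frac{\Lambda}{100}(D+e^{-d})$.
\end{lem}

The third lemma says that the memory retains only a small part of each $U$. Its Frobenius bound is essentially the bound on the Fisher information of a quantized sample in \cite{BHO}.

\begin{lem}\label{lem:retain}
Let $t<t_1$ and $U\in\Uc_t$. There is a matrix $V$, which is a function of $(\Gc_t,S_t)$, with the following properties.
\begin{enumerate}[1.]
\item We have $\|V\|\le1$ and $\|V\|_F^2\le\eps d$, and $V=0$ when $S_t=\partial$. Given $\Gc_t$, the matrix $V$ is independent of $y$. If $t<t_0$, it does not depend on $x$.
\item If $v$ is a function of $\Gc_t$ and the chain, and $\|v\|\le1$, then
\[
|\E\ip{Uv}{\Gamma y}|\le\sqrt{\Psi\;\E\big[\chi\|Vv\|^2\big]}+e^{-d}.
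\]
\end{enumerate}
\end{lem}

The fourth lemma turns a learner for the whole chain into a learner for either half.

\begin{lem}\label{lem:halves}
Suppose that $\Hard(\ell,\Delta;a,\eta,\xi)$ holds.
\begin{enumerate}[1.]
\item Let $t_0\le t<t_1$ and $t-t_0<\Delta$. Let the matrix $B$ be a function of $(\Gc_t,S_t)$ that vanishes when $\chi=0$ or $S_{t-1}=\partial$. If $\|B\|\le1$ and $\|B\|_F^2\le\omega'd$, then
\[
\E\|By\|^2\le p(a\omega'+\eta)+\xi .
\]
\item Let $t_0<t\le t_1$, $t_1-t<\Delta$ and $U\in\Uc_t$. Let $v$ be a function of $\Gc_t$ and the first half of the chain. If $\|v\|\le1$, and $v=0$ when $S_{t-1}=\partial$, then
\[
|\E\ip{Uv}{\Gamma y}|^2\le\Psi\,\Big(\E\|v\|^2\cdot\min\{1,a\omega+\eta\}+\xi\Big).
\]
\end{enumerate}
\end{lem}

\subsection{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

In Steps 1 and 2 we assume that $\Hard(\ell,\Delta;a,\eta,\xi)$ holds, where $\Delta\ge1$ is an integer and
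\begin{equation}\label{eq:adm}
L\le\ell,\qquad 2\ell+1\le H,\qquad a\ge6,\qquad \max\{\nu,a\eps\}\le\eta\le\frac1a,\qquad \xi\ge2e^{-d}.
\end{equation}
We consider a learner for a chain of length $2\ell+1$. If its delay is zero, Lemma~\ref{lem:base} already gives the bounds claimed in both steps. So we assume $t_0<t_1$.

We first record three bounds for a single window $t$.
\begin{enumerate}[(i)]
\item If $t<t_0$, then \eqref{eq:D} holds with $D=p\eps$. Indeed, $x$ is independent of $(\chi,V,M,W_1)$, so $\E[\chi\|Vy\|^2]=\E[\chi\|V\|_F^2]/d\le p\eps$. Now apply Lemma~\ref{lem:retain} with $v=y$.
\item If $t_0\le t<t_1$ and $t-t_0<\Delta$, then \eqref{eq:D} holds with $D=p(a\eps+\eta)+\xi$. This follows from Lemma~\ref{lem:retain} with $v=y$ and Lemma~\ref{lem:halves}.1 with $B=V$.
\item If $t>t_0$ and $t_1-t<\Delta$, then \eqref{eq:D} holds with $D=p(a\omega+\eta)+\xi$. This follows from Lemma~\ref{lem:halves}.2 with $v=y\,\ind\{S_{t-1}\ne\partial\}$. Here $\E\|v\|^2\le p$, and $\Gamma=0$ when $S_{t-1}=\partial$.
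\end{enumerate}

\paragraph{Step 1: doubling the delay.}
We claim that
\begin{equation}\label{eq:double}
\Hard(2\ell+1,\,2\Delta;\ \Lambda a,\ \Lambda\eta,\ \Lambda\xi)\quad\text{holds.}
\end{equation}
If $t_1-t_0\le2\Delta-1$, every window falls under (i), (ii) or (iii). Since $a\eps\le\eta$, we may take $D=p(a\omega+2\eta)+\xi$ for all of them. Lemma~\ref{lem:ibp} gives
\[
\Psi\le2p\omega+\tfrac\Lambda{100}\big(p(a\omega+2\eta)+2\xi\big)\le p(\Lambda a\omega+\Lambda\eta)+\Lambda\xi .
\]

\paragraph{Step 2: reducing the error.}
We claim that
\begin{equation}\label{eq:reset}
\Hard\Big(2\ell+1,\,\Delta;\ \Lambda,\ \tfrac\Lambda{10}(\eta^2+a\eps+\nu),\ \Lambda\xi\Big)\quad\text{holds.}
\end{equation}
Let $t_1-t_0<\Delta$. Windows $t<t_0$ fall under (i). For $t=t_0$ and $t=t_1$ we use (ii) and (iii) with the parameters of Lemma~\ref{lem:base}. They give \eqref{eq:D} with
\begin{equation}\label{eq:ends}
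D=p(6\eps+\nu)+2e^{-d}\qquad\text{and}\qquad D=p(6\omega+\nu)+2e^{-d},
\end{equation}
respectively.

Now let $t_0<t<t_1$ and $U\in\Uc_t$. We split $y$ into a part that can be located from $\Gc_t$ and a part that is spread over many directions. Let
\[
C=\E[yy^T\mid\Gc_t],\qquad R=\lceil\eta d/a\rceil .
\]
By \eqref{eq:params} and \eqref{eq:adm}, $1\le\eps d\le\eta d/a\le d$. Hence $R\le d$ and $R\le2\eta d/a$. Let $P$ be the projection onto $R$ leading eigenvectors of $C$, chosen measurably, and set $P=0$ when $S_{t-1}=\partial$. Since $P$ is a function of $\Gc_t$, Lemma~\ref{lem:halves}.1 gives
\begin{equation}\label{eq:known}
\E\tr(PC)=\E\|Py\|^2\le p\Big(\frac{aR}d+\eta\Big)+\xi\le3p\eta+\xi .
\end{equation}

The part $Py$ is short, and it must still be carried through the second half of the chain. Lemma~\ref{lem:halves}.2 with $v=Py$, together with \eqref{eq:known} and $a\eta\le1$, gives
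\begin{equation}\label{eq:D1}
|\E\ip{UPy}{\Gamma y}|\le\sqrt{\Psi D_1},\qquad D_1=3p(\omega+\eta^2)+2\xi .
\end{equation}

For the other part, take $V$ from Lemma~\ref{lem:retain}. When $S_{t-1}\ne\partial$ we have $\|(I-P)C(I-P)\|\le\tr(PC)/R$, and otherwise $V=0$. Since $V$ and $y$ are independent given $\Gc_t$,
\[
\E\|V(I-P)y\|^2\le\frac{\eps d}R\,\E\tr(PC)\le\frac{a\eps}\eta(3p\eta+\xi)\le3pa\eps+\xi=:D_2 .
\]
Lemma~\ref{lem:retain} with $v=(I-P)y$ then gives
\begin{equation}\label{eq:D2}
|\E\ip{U(I-P)y}{\Gamma y}|\le\sqrt{\Psi D_2}+e^{-d}.
\end{equation}

Adding \eqref{eq:D1} and \eqref{eq:D2} shows that \eqref{eq:D} holds for this window with $2D_1+2D_2$. In view of (i) and \eqref{eq:ends}, the value
\[
D=6p(\omega+\eta^2+a\eps+\nu)+6\xi
\]
serves for all windows. Lemma~\ref{lem:ibp} now gives \eqref{eq:reset}.

\paragraph{Step 3: iteration.}
By Lemma~\ref{lem:base}, $\Hard(L,1;\Lambda,\Lambda^{-2i-1},2e^{-d})$ holds. Apply Step 1 a total of $i$ times. After $j\le i$ applications,
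\[
(a,\eta)=(\Lambda^{j+1},\ \Lambda^{j-2i-1}).
\]
These pairs satisfy \eqref{eq:adm}, because $\eps\le\nu=\Lambda^{-3i-3}$. For $j=i$, each of $\eta^2$, $a\eps$ and $\nu$ is at most $\Lambda^{-2i-2}$. One application of Step 2 therefore returns us to $(a,\eta)=(\Lambda,\Lambda^{-2i-1})$, and the cycle can be repeated.

Stop after $h$ steps in all, where $h\ge0$ is the largest integer with $2^h(L+1)\le H/10$. Each step doubles $\ell+1$, and at most $h/(i+1)$ steps fail to double $\Delta$. We obtain $\Hard(\ell,\Delta;a,\eta,\xi)$ with
\begin{equation}\label{eq:final}
\ell\le\frac H{10},\qquad a\le\Lambda^{i+1},\qquad \eta\le\Lambda^{-i-1},\qquad \xi\le2\Lambda^{\log_2H}e^{-d},
\end{equation}
and, by \eqref{eq:params},
\begin{equation}\label{eq:Delta}
H\ge\Delta\ge2^h\,H^{-1/(i+1)}\ge\frac{H^{1-1/(i+1)}}{20(L+1)}\ge\frac{H^{1-1/(i+1)}}{860\,i\log_2H}.
\end{equation}

\paragraph{Step 4: from an algorithm to a learner.}
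Draw a problem in $\Fam(H,d)$ as follows. The matrices $M_1,\dots,M_\ell$ form a Haar chain, all other $M_j$ equal $I$, and $x$ is uniform on the sphere. Given an $m$-bit algorithm, we build a learner with $t_0=1$ and $t_1=\Delta$.

By \eqref{eq:hyp} and \eqref{eq:Delta}, the $k$ samples can be divided into $\Delta$ segments of at most $\lfloor K/8\rfloor$ samples. The learner simulates one segment in each window and draws the block indices with its own coins. In a sample with index $j$, the two state vectors $(g,g')$ are jointly Gaussian, with identity covariances and $\E[gg'^T]=\rho M_j$. They therefore have the law of $(\rho M_jg'+\sigma z,\ g')$. For $1\le j\le\ell$, the learner takes this pair from an unused column of the batch for $M_j$. For other $j$ it generates the pair itself. It computes rewards from $x$.

If a batch runs out of columns, the learner halts. Each index occurs at most $d/8$ times per segment on average. By the Chernoff bound, the probability that this ever happens is at most $H^2e^{-d/24}$. Outside this event, the simulation can be coupled to agree with a true run. The learner has $2^m+1\le e^m$ states.

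The learner outputs the projection $Q$ onto the span of the $H$ blocks of $\hat\theta(k)$. Its width is $H/d$. By \eqref{eq:P}, \eqref{eq:final} and \eqref{eq:params},
\[
\E\|QWx\|^2\le\Lambda^{i+1}\frac Hd+\Lambda^{-i-1}+2\Lambda^{\log_2H}e^{-d}\le H^{-13}.
\]
By Markov's inequality, the true run satisfies $\|QWx\|\le0.1$ with probability at least $1-100H^{-13}-H^2e^{-d/24}\ge1-1/H$.

\paragraph{Step 5: the estimation error.}
Suppose that $\|QWx\|\le0.1$. By \eqref{eq:star}, $\|\theta_j^*\|=\beta^j\|\theta_0^*\|$ for $0\le j<H$, and
\[
\theta_0^*=x+\beta^HW\theta_0^*,\qquad \theta_j^*=\beta^jW\theta_0^*\quad(\ell\le j<H).
\]
Since $\beta^H\le e^{-1}<0.37$, we have $\|\theta_0^*-x\|\le0.37\|\theta_0^*\|$. For $j\ge\ell$, the distance from $\theta_j^*$ to the line through $Wx$ is therefore at most $0.37\|\theta_j^*\|$. It follows that $\|Q\theta_j^*\|\le0.47\|\theta_j^*\|$. As $\hat\theta_j(k)$ lies in the range of $Q$,
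\[
\|\hat\theta_j(k)-\theta_j^*\|^2\ge\|(I-Q)\theta^*_j\|^2\ge0.77\,\|\theta_j^*\|^2\qquad(\ell\le j<H).
\]
The share of $\|\theta^*\|^2$ in the blocks $j<\ell$ is
\[
\frac{1-\beta^{2\ell}}{1-\beta^{2H}}\le\frac{2\ell(1-\beta)}{1-e^{-2}}\le\frac14,
\]
because $\ell\le H/10$ and $1-\beta\le1.01/H$. Hence $\|\hat\theta(k)-\theta^*\|^2\ge0.57\|\theta^*\|^2$. This event has probability at least $1-1/H$ for the random problem, and so also for some fixed problem. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

Let $\zeta=r-\psi^T\theta^*$. For a sample with index $j$, equation \eqref{eq:star} gives $\zeta=\gamma\sigma\sqrt H\ip{z}{\theta^*_{j-1}}$. Consequently
\begin{equation}\label{eq:noise}
\E[\zeta\phi]=0,\qquad \E\zeta^2\le\sigma^2\|\theta^*\|^2,\qquad \E\big[\zeta^2\|\phi\|^2\big]\le K\sigma^2\|\theta^*\|^2 .
\end{equation}

\noindent 1. The error $e=\bar\theta-\theta^*$ is updated to $e^+=e-\alpha(\psi^Te)\phi+\alpha\zeta\phi$. Condition on $e$. Since $\phi$ and $\phi'$ both have identity second moment,
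\[
2\E[(\phi^Te)(\psi^Te)]=\E(\psi^Te)^2+(1-\gamma^2)\|e\|^2 .
\]
This is a form of the splitting identity in \cite{LiuO}. Given $j$, the variables $g$ and $\psi^Te$ are centered and jointly Gaussian. Hence
\[
\E\big[\|\phi\|^2(\psi^Te)^2\big]\le H(d+2)\,\E(\psi^Te)^2\le3K\,\E(\psi^Te)^2 .
\]
Using \eqref{eq:noise} and $1-\gamma^2\ge1/H$, we obtain
\[
\E\|e^+\|^2\le\Big(1-\frac\alpha H\Big)\|e\|^2-\alpha(1-6K\alpha)\,\E(\psi^Te)^2+2\alpha^2K\sigma^2\|\theta^*\|^2 .
\]
For $\alpha=1/(6K)$ the middle term vanishes. Iterating gives the claim, since $2\alpha KH\sigma^2=1/(3H^3)$.

A single agent can run this recursion with finitely many bits. After each step it projects onto the ball of radius $H$, which contains $\theta^*$. It then rounds each coordinate toward zero to a multiple of $K^{-10}$. This adds at most $5HK^{-9}$ to the squared error per step, and hence at most $30K^{-6}$ to the final bound, while $\|\theta^*\|\ge1/2$. The state occupies $O(K\log K)$ bits.

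\medskip
\noindent 2. Suppose that $n_j$ samples have index $j$. Collect their vectors $g$ and $z$ as the columns of matrices $G_j$ and $Z_j$. Multiplying block $j$ of the LSTD equations by $(G_jG_j^T)^{-1}$ turns them into
\[
\hat\Ab\hat\theta=b,\qquad \hat\Ab=I-\beta\Mb-\gamma\sigma\Eb,\qquad (\Eb\theta)_j=E_j\theta_{j-1},\qquad E_j=(G_jG_j^T)^{-1}G_jZ_j^T .
\]
Given $G_j$, we can write $E_j=(G_jG_j^T)^{-1/2}Z_j'$, where $Z_j'$ is a $d\times d$ standard Gaussian matrix.

We use the following standard bounds \cite[Theorem II.13]{DS}. For a standard Gaussian matrix with dimensions $n'\le n''$ and for $u>0$,
\begin{equation}\label{eq:gauss}
\Pp\big(s_{\max}>\sqrt{n''}+\sqrt{n'}+u\big)\le e^{-u^2/2},\qquad
\Pp\big(s_{\min}<\sqrt{n''}-\sqrt{n'}-u\big)\le e^{-u^2/2},
\end{equation}
where $s_{\max}$ and $s_{\min}$ are the extreme singular values. Together with the Chernoff bound, they show that with probability at least $1-3He^{-d/2}$, for every $j$,
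\begin{equation}\label{eq:good}
n_j\ge\frac k{2H}\ge16d,\qquad s_{\min}(G_j)\ge\frac{\sqrt{n_j}}2,\qquad \|Z_j'\|\le3\sqrt d .
\end{equation}
On this event $\|\Eb\|\le3/2$, and
\begin{equation}\label{eq:smin}
s_{\min}(\hat\Ab)\ge\frac1H-\frac3{2H^2}\ge\frac3{4H}.
\end{equation}
Therefore $\|\hat\theta-\theta^*\|=\|\hat\Ab^{-1}\gamma\sigma\Eb\theta^*\|\le\frac2H\|\theta^*\|$. \qed

\subsection{Proof of Corollary~\ref{cor:ls}}

We have $\E[\psi\psi^T]=\Ab^T\Ab+\gamma^2\sigma^2I$ and $\E[r\psi]=\Ab^Tb=\Ab^T\Ab\theta^*$. The singular values of $\Ab$ lie in $[1/H,2]$. This gives the bound on the condition number, and also
\[
\|\theta^\circ\|\le\|\theta^*\|,\qquad \|\theta^\circ-\theta^*\|\le H^{-2}\|\theta^*\| .
\]
The pair $(\psi,r)$ is a function of one sample, so the lower bound follows from Theorem~\ref{thm:lower}.

For the upper bound, let $\mathbf X$ be the matrix whose rows are $k'\ge32K$ sampled vectors $\psi^T$. Work on the event \eqref{eq:good}, with $k'$ in place of $k$. For any $e\in\R^K$, take the entries of $\mathbf Xe$ that belong to index $j$ and project them onto the range of $G_j^T$. The result is $\sqrt H\,G_j^T(\hat\Ab e)_j$. By \eqref{eq:good} and \eqref{eq:smin},
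\[
\|\mathbf Xe\|^2\ge\frac{k'}8\|\hat\Ab e\|^2\ge\frac{k'}{15H^2}\|e\|^2 .
\]
For the least-squares estimate, $\mathbf X(\hat\theta-\theta^*)$ is an orthogonal projection of the vector of residuals $\zeta$. By \eqref{eq:noise} and Markov's inequality, that vector has squared norm at most $k'H^{-3}\|\theta^*\|^2$ with probability at least $1-1/H$. Thus $\|\hat\theta-\theta^*\|^2\le15\|\theta^*\|^2/H$ with probability at least $1-2/H$. The claim follows from the bound on $\|\theta^\circ-\theta^*\|$. \qed

\section{Conclusion and Discussion}

We have shown that the sample advantage of LSTD over TD(0) cannot, in general, be obtained with substantially less than quadratic memory. On our family the advantage is a factor of the horizon. No algorithm within the stated memory, centralized or distributed, improves on TD(0) by more than $H^{\delta}$ and a logarithmic factor. Some polynomial dependence on the horizon and on the condition number, as in the bounds of \cite{DMR}, is therefore unavoidable for such algorithms even when it is statistically unnecessary.

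Several questions remain. We do not know the exact tradeoff when the memory lies between $K^2/\mathrm{poly}(H)$ and $K^2$. Our argument needs transition noise of inverse polynomial size, and it does not cover deterministic dynamics. Finally, our constraint is on the total memory of the network. A very large network can hold the matrix collectively, and the limits there should come from communication.

\appendix
\section{Supplementary Documents}\label{app}

We use the following concentration inequality \cite[Theorem 5.17]{Meckes}. Let $F$ be a function of independent Haar matrices in $SO(d')$. If $F$ is $c$-Lipschitz for the $\ell_2$-sum of the Frobenius distances, then
\[
\Pp(F\ge\E F+u)\le\exp\Big(-\frac{(d'-2)u^2}{24c^2}\Big).
\]
In particular, if $d'\ge d/2$ and $c=\sqrt{\ell/d}$, then $d'-2\ge d/4$ and
\begin{equation}\label{eq:conc}
\Pp\big(F\ge\E F+\sqrt{200\ell\eps}\big)\le e^{-2m}.
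\end{equation}

\subsection{Proof of Lemma~\ref{lem:base}}

Here $t_0=t_1$. Write $X$ for the data of this window. For a state $z$, run the window from $z$ with data $X$. Let $w(z,X)$ be the probability of survival. Define $F_z\ge0$ by
\[
F_z^2=\E_{x,\,\mathrm{coins}}\big[\|QWx\|^2\bigm|\text{survival}\big],
\]
with $F_z=0$ if $w(z,X)=0$. Thus $F_z\le1$ is a function of $X$ and the chain. Since the decision to halt does not use $x$, the input remains uniform given survival. For any $u\ge0$,
\begin{equation}\label{eq:union}
\Psi=\E\big[w(S_{t_0-1},X)\,F_{S_{t_0-1}}^2\big]\le pu^2+\Pp\big(\max_zF_z>u\big).
\end{equation}

Let $G_j,Z_j$ be the Gaussian matrices in the batch for $M_j$, and let $\Pi_j$ be the projection onto the range of $G_j$. Condition on $\Hc=(G_j,M_jG_j,Z_j)_{j\le\ell}$, which determines $X$. The matrices $M_j$ remain independent. Each is a fixed rotation times a Haar rotation of the range of $I-\Pi_j$, a space of dimension $d-n\ge d/2$.

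For fixed $X$, the function $F_z$ is a seminorm in $W$ and is at most $\|W\|_F/\sqrt d$. Also $\|W-W'\|_F\le\sum_j\|M_j-M_j'\|_F$ for two chains. So $F_z$ is $\sqrt{\ell/d}$-Lipschitz, and \eqref{eq:conc} applies to it given $\Hc$.

We next bound its conditional mean. Put $x_j=M_j\cdots M_1x$ and $C_j=\E[x_jx_j^T\mid\Hc,x]$. Averaging over the unknown part of $M_j$ gives
\[
C_j=M_j\Pi_jC_{j-1}\Pi_jM_j^T+\frac{\tr\big((I-\Pi_j)C_{j-1}\big)}{d-n}\,M_j(I-\Pi_j)M_j^T .
\]
Let $u_0=x$ and $u_j=M_j\Pi_ju_{j-1}$. Since $\tr C_{j-1}=1$, induction gives $C_j\preceq u_ju_j^T+\frac2dI$. Given $\Hc$ and $x$, the output from the fixed state $z$ is independent of the chain. Therefore
\[
\E[F_z^2\mid\Hc]\le2\omega+F_*^2,\qquad F_*=\frac{\|M_\ell\Pi_\ell\cdots M_1\Pi_1\|_F}{\sqrt d}.
\]

Now condition only on the projections $\Pi_j$. The matrices $M_j$ are then Haar on $SO(d)$, so $\E F_*^2=(n/d)^\ell\le2^{-\ell}$. The function $F_*$ is also $\sqrt{\ell/d}$-Lipschitz. Apply \eqref{eq:conc} to $F_*$ and to each of the at most $e^m$ functions $F_z$. With probability at least $1-2e^{-m}\ge1-2e^{-d}$,
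\[
\max_zF_z\le u:=\sqrt{2\omega}+2^{-\ell/2}+2\sqrt{200\ell\eps}.
\]
By \eqref{eq:params} and $L\le\ell\le H$,
\[
u^2\le6\omega+3\cdot2^{-\ell}+2400\ell\eps\le6\omega+\nu .
\]
The lemma follows from \eqref{eq:union}. \qed

\subsection{Proof of Lemma~\ref{lem:ibp}}

Condition on $x$ and on both halves of the chain, and let $\bar\Gamma(M)$ be the conditional mean of $\Gamma$ given also $M$. The learner depends on $M$ only through the matrices $\rho MG_t+\sigma Z_t$. Given the $G_t$, these have Gaussian densities that are smooth in $M$. Since $\Gamma$ is bounded, we may differentiate under the integral.

For a skew-symmetric matrix $T$, let $\nabla_T$ denote the derivative along $u\mapsto e^{uT}M$ at $u=0$. Differentiating the Gaussian densities gives
\[
\nabla_T\bar\Gamma(M)=\frac\rho\sigma\sum_{t\le t_1}\E\big[\Gamma\,\ip{Z_t}{TMG_t}\bigm|M\big]
=\frac\rho\sigma\sum_{t\le t_1}\E\big[\Gamma\,\ip{\Omega_t}{T}\bigm|M\big].
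\]
Also $\nabla_Ty=Ty$. By invariance of Haar measure, $\nabla_T\ip{Ty}{\bar\Gamma(M)y}$ has mean zero. Expanding the derivative and removing the conditioning, we get
\begin{equation}\label{eq:T}
0=\E\ip{T^2y}{\Gamma y}+\E\ip{Ty}{\Gamma Ty}+\frac\rho\sigma\sum_{t\le t_1}\E\big[\ip{\Omega_t}{T}\ip{Ty}{\Gamma y}\big].
\end{equation}
Sum \eqref{eq:T} over $T=e_je_l^T-e_le_j^T$ with $j<l$, where $e_1,\dots,e_d$ is the standard basis. For a unit vector $y$ and any matrix $\Omega$,
\[
\sum_TT^2=-(d-1)I,\qquad \sum_T(Ty)(Ty)^T=I-yy^T,\qquad \sum_T\ip{\Omega}{T}T=\Omega-\Omega^T .
\]
We arrive at the identity
\begin{equation}\label{eq:stein}
\Psi=\frac{\E\tr\Gamma}d+\frac\rho{\sigma d}\sum_{t\le t_1}\E\ip{(\Omega_t-\Omega_t^T)y}{\Gamma y}.
\end{equation}

The first term is at most $p\omega$, since $\tr\Gamma=\|Q\|_F^2\le\chi\omega d$. By \eqref{eq:gauss}, the indicator in the definition of $U_t$ vanishes with probability at most $2e^{-2d}$. Moreover $\E\|\Omega_ty\|^2=\E\|\Omega_t^Ty\|^2=dn\le d^2/2$. By the Cauchy--Schwarz inequality, replacing $\Omega_t/d$ by $16U_t$, or $\Omega_t^T/d$ by $16U_t^T$, changes the corresponding expectation by at most $e^{-d}$.

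There are at most $2H$ such expectations, and $1/\sigma=H^2$. So \eqref{eq:D} and \eqref{eq:stein} give
\[
\Psi\le p\omega+32H^3\sqrt{\Psi D}+34H^3e^{-d}\le p\omega+\frac\Psi2+512H^6D+34H^3e^{-d}.
\]
The lemma follows because $1024H^6\le\Lambda/100$. \qed

\subsection{Proof of Lemma~\ref{lem:retain}}

Let $\bar U=\E[U\mid\Gc_t,S_t]$ and
\[
V=\bar U\,\ind\{\|\bar U\|_F^2\le\eps d\}\,\ind\{S_t\ne\partial\}.
\]
The pair $(U,S_t)$ is computed from $\Gc_t$, from $(G_t,Z_t)$ and from the coins of window $t$. The last two are independent of $\Gc_t$ and the chain. So $(U,S_t)$ is independent of the chain given $\Gc_t$. For $t<t_0$ its conditional law does not involve $x$. Together with $\|U\|\le1$, this proves part 1.

We next show that
\begin{equation}\label{eq:frob}
\Pp\big(\|\bar U\|_F^2>\eps d\big)\le e^{-d}.
\end{equation}
Condition on $\Gc_t$ and fix a matrix $\Theta$. Given $G_t$ with $\|G_t\|\le4\sqrt d$, the variable $\ip{\Theta}{\Omega_t}/(16d)$ is centered Gaussian with variance at most $\|\Theta\|_F^2/(16d)$. The same holds for $\Omega_t^T$. The truncation in $U$ is invariant under $Z_t\mapsto-Z_t$, and truncation can only decrease the hyperbolic cosine. Hence
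\[
\E e^{\ip{\Theta}{U}}=\E\cosh\ip{\Theta}{U}\le e^{\|\Theta\|_F^2/(32d)} .
\]
Consider a value of $S_t$ with conditional probability $q>0$, and the corresponding value of $\bar U$. Jensen's inequality gives
\[
\ip{\Theta}{\bar U}\le\frac{\|\Theta\|_F^2}{32d}+\ln\frac1q .
\]
Taking $\Theta=16d\,\bar U$ yields $\|\bar U\|_F^2\le\ln(1/q)/(8d)$. If $q\ge e^{-2m}$, this is at most $m/d=\eps d$. The values with $q<e^{-2m}$ have total probability at most $e^{-m}\le e^{-d}$. This proves \eqref{eq:frob}.

Finally, condition on the chain, $\Gc_t$ and $S_t$. The vectors $v$ and $y$ are then fixed, and $U$ has mean $\bar U$. Because $t<t_1$, the output $Q$ is computed from $S_t$, $x$ and later windows. It is therefore conditionally independent of $U$, and
\[
\E\ip{Uv}{\Gamma y}=\E\ip{\bar Uv}{\Gamma y}.
\]
Since $\Gamma=0$ when $S_t=\partial$, inequality \eqref{eq:frob} allows us to replace $\bar U$ by $V$ at a cost of $e^{-d}$. Part 2 now follows from the Cauchy--Schwarz inequality and $\|\Gamma y\|\le\chi\|QWx\|$. \qed

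\subsection{Proof of Lemma~\ref{lem:halves}}

\noindent 1. Fix $M$ and the second half of the chain. The first half is still a Haar chain of length $\ell$. We define a learner for it that runs the given learner and generates the missing batches with its own coins. It has the same states, and it makes the same decision to halt before $x$ is shown in window $t_0$.

In window $t$ it knows $\Gc_t$ and can compute $S_t$. It outputs $BM$. It has delay $t-t_0<\Delta$ and width $\omega'$, and its score is the conditional mean of $\|BMW_1x\|^2=\|By\|^2$. Apply \eqref{eq:P} and average over the fixed matrices. The survival probabilities average to $p$, which proves the claim.

\medskip
\noindent 2. Let $\Omega=\Omega_t$ if $U=U_t$, and $\Omega=\Omega_t^T$ if $U=U_t^T$. On the event $v\ne0$, put
\[
x'=\frac{\Omega v}{\|\Omega v\|}.
\]
Given $\Gc_t$ and the chain, $Z_t$ and $MG_t$ are independent standard Gaussian matrices. So $\Omega v$ is almost surely nonzero and has a rotation invariant law. Thus $x'$ is uniform on the sphere, whatever the values of $\Gc_t$ and the chain. On $v=0$, let $x'$ be an independent uniform vector. Since $Uv$ is a multiple of $x'$ of length at most $\|v\|$, the Cauchy--Schwarz inequality gives
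\begin{equation}\label{eq:weighted}
|\E\ip{Uv}{\Gamma y}|^2\le\Psi\;\E\|QW_2Uv\|^2\le\Psi\;\E\big[\|v\|^2\,\|QW_2x'\|^2\big].
\end{equation}

Now fix $x$, $M$ and the first half of the chain. We define a learner for the second half, whose input is shown in window $t$.
\begin{enumerate}[(a)]
\item Before window $t$ it runs the given learner and generates the missing batches itself.
\item In window $t$ it receives its own batches and generates those of the first half. It now knows $\Gc_t$, so it can compute $v$. It halts with probability $1-\|v\|^2$.
\item If it survives, it is shown a uniform input. It draws $(G_t,Z_t)$ from their conditional law given that $x'$ equals this input, and forms the batch for $M$.
\item It runs the given learner through window $t_1$ and outputs the same $Q$.
\end{enumerate}
This learner has the same states as the given one, width $\omega$, and delay $t_1-t<\Delta$.

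Because $x'$ is uniform and independent of $\Gc_t$ and the chain, step (c) gives $(G_t,Z_t)$ their correct law. The surviving runs therefore have the law of the original runs, weighted by $\|v\|^2$. After averaging over the fixed variables, the survival probability is $\E\|v\|^2$ and the score is the last expectation in \eqref{eq:weighted}. By \eqref{eq:P}, and since a score never exceeds the survival probability, that expectation is at most
\[
\E\|v\|^2\cdot\min\{1,a\omega+\eta\}+\xi .
\]
Substituting this in \eqref{eq:weighted} completes the proof. \qed

\end{document}
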